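\documentclass[a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Fact}[Theorem]{Fact}

\newcommand{\Ff}{{\mathbb F}}
\newcommand{\Zz}{{\mathbb Z}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\Aut}{\mathrm{Aut}}
\renewcommand{\phi}{\varphi}

\title{A polylogarithmic vertex condition\\ characterizes rank $3$ graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We show that a strongly regular graph on $v$ vertices has rank $3$
  as soon as it satisfies the $t$-vertex condition for some
  $t \geq C (\log v)^{42}$, where $C$ is an absolute constant.
  This is Klin's conjecture with a polylogarithmic bound on $t$
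  in place of a constant one.
\end{abstract}

\section{Introduction}

A graph $\Gamma$ on $v$ vertices has the {\it $t$-vertex condition}
if the following holds for each graph $T$ on at most $t$ vertices and all
distinct $x_0, y_0 \in T$. The number of embeddings of $T$ into $\Gamma$,
as an induced subgraph, which send $(x_0,y_0)$ to $(x,y)$ takes one value
on all adjacent pairs $(x,y)$, and one value on all distinct nonadjacent pairs.
This notion goes back to Hestenes and Higman \cite{HH1971},
and it interpolates between regularity and symmetry.
Leaving aside complete and edgeless graphs, for $t=3$ it says that $\Gamma$
is strongly regular. For $t=v$ we can take $T=\Gamma$, so it says that
$\Aut(\Gamma)$ is transitive on ordered edges and on ordered nonedges,
that is, $\Gamma$ is a {\it rank $3$ graph}. These graphs are all known,
see \cite{BvM}.

The basic question is how large $t$ has to be before regularity forces
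symmetry. Klin conjectured that some absolute constant $t_0$ is enough,
see \cite{FKM1994,Reichard2015}. Work on the conjecture has produced lower
bounds. Ivanov \cite{Ivanov1989} found a graph with the $5$-vertex condition
which is not of rank $3$, and Reichard \cite{Reichard2015} showed that
$t_0 \geq 8$ by means of generalized quadrangles of order $(q,q^2)$.
Brouwer, Ihringer and Kantor \cite{BIK2023} gave a prolific construction for
$t=4$. Ihringer \cite{Ihringer2023} twisted the rank $3$ graph $D_{5,5}(q)$
into a graph with the same parameters and two orbits on vertices, and observed
that for $q=2$ even the $4$-vertex condition survives the twist.
In the other direction, we are not aware of any result which derives rank $3$,
for all strongly regular graphs, from the $t$-vertex condition with $t = o(v)$.
We prove the following.

\begin{Theorem}\label{thm:main}
 There is an absolute constant $C$ such that every strongly regular graph
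 on $v$ vertices which satisfies the $t$-vertex condition for some
 $t \geq C (\log v)^{42}$ is a rank $3$ graph.
\end{Theorem}

Thus any failure of rank $3$, however the graph was constructed,
shows up in the count of a single subgraph of polylogarithmic size.
Klin's conjecture itself remains open. We have not optimized the exponent,
and our method cannot go below $\log v$.
The proof does not use the classification of finite simple groups.

Bounds on the Weisfeiler-Leman dimension do not by themselves give such a result,
since the Weisfeiler-Leman algorithm has access to graphs $T$
of small treewidth but arbitrary size. Nor is there a general principle of
this kind for coherent configurations: Evdokimov and Ponomarenko \cite{EP1999}
constructed $t$-closed configurations on $O(t)$ points which do not come
from a group.

The proof has two halves. In \S\ref{sec:aut} we show that $\Gamma$ has
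rank $3$ provided that small subgraph counts, relative to a few fixed vertices,
tell apart a fair share of all pairs of vertices. Here we reduce the counts
modulo a small prime, and we borrow two devices from circuit complexity
which are recalled in \S\ref{sec:modp}. In \S\ref{sec:sep} we show that
such counts exist, except in triangular and lattice graphs.
This is obvious for dense graphs, but not for sparse ones.
The idea is that otherwise a random tuple of vertices looks the same in every
ordering, like an indiscernible set in model theory. Antisymmetrizing
over its entries then gives more than $v$ pairwise orthogonal
nonzero vectors in $\mathbb{R}^v$.

\section{Strongly regular graphs and subgraph counts}

See \cite{BvM} for the standard facts used below.
Throughout, $\Gamma$ is a strongly regular graph with parameters
$(v,k,\lambda,\mu)$, vertex set $X$ and adjacency matrix $A$, and $\Gamma$
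satisfies the $t$-vertex condition. Put $L = \lceil \log_2 v \rceil$.
The {\it density} of $Y \subseteq X$ is $|Y|/v$, and $\Gamma(Y)$ is the set
of vertices with a neighbor in $Y$. A set $Z$ {\it splits} $Y$ if $Y$
meets both $Z$ and $X \setminus Z$. The constants in $O(\cdot)$ and
$\Omega(\cdot)$ are absolute.

\subsection{Bounding parameters}

The hypothesis and the conclusion of Theorem \ref{thm:main} are invariant
under taking complements, and disjoint unions of cliques of equal size
have rank $3$. Small graphs are covered by choosing $C$ so that $t \geq v$.
Hence, we assume from now on that $v > 5$, $k \leq (v-1)/2$ and $0 < \mu < k$.
Then $\Gamma$ is primitive and has eigenvalues $k > r > -m$ with
$r \geq 1$ and $m \geq 2$, where
\[
  rm = k-\mu, \qquad r-m = \lambda-\mu, \qquad
  \mu(v-k-1) = k(k-\lambda-1).
\]
The last equation gives $\mu v \leq 2k^2$. Put
\[
  \eta = \frac1m + \frac{\mu}{k}, \qquad \rho = \min\{\eta, \tfrac12\}.
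\]

\begin{Fact}\label{fact:eta}
  \leavevmode
  \begin{enumerate}
    \item Two distinct vertices have at most $\eta k$ common neighbors.
    \item Let $Z \subseteq X$ have density $\delta$. Among the ordered adjacent
    pairs, the proportion which lies in $Z \times Z$ is at most
    $\delta^2 + \rho\delta(1-\delta)$. The same holds among the ordered
    pairs of distinct nonadjacent vertices.
  \end{enumerate}
\end{Fact}
\begin{proof}
  We have $r < k/m$, so $\lambda$ and $\mu$ are at most $\mu + r \leq \eta k$.
  Decomposing $1_Z$ into eigenvectors gives the bound in the second part with
  $r/k$ in place of $\rho$, and $r/k < 1/m \leq \rho$.
  For the complement of $\Gamma$ the corresponding ratio is
  $(m-1)/(v-k-1) < 1/(r+1) \leq \frac12$. This ratio is also at most $\eta$,
  as $\lambda \geq 0$ gives $m \leq \mu+r \leq \eta k \leq \eta(v-k-1)$.
\end{proof}

As in Spielman's isomorphism test \cite{Spielman1996}, we treat Latin square
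graphs and Steiner graphs separately. We need the following sharpening of
Neumaier's claw bound \cite{Neumaier1979}, which is the main theorem of Koolen,
Lv, Markowsky and Park \cite{KLMP2025}. If $\Gamma$ is primitive,
$m$ is an integer, and
\[
  \lambda > \tfrac83 m(\mu-1) - \tfrac23 \mu + 3m - \tfrac{10}{3},
\]
then $\Gamma$ is the collinearity graph of a partial geometry with $m$ lines
on each point, in which a point off a line is collinear with exactly $\alpha$
of its points, where $\alpha = m-1$ or $\alpha = m$.

\begin{Fact}\label{fact:claw}
  If $k > 5m^2\mu$, then $\Gamma$ is the collinearity graph of
  such a partial geometry.
\end{Fact}
\begin{proof}
  As $k \neq 2\mu$, $\Gamma$ is not a conference graph, so $m$ is an integer.
  If $\Gamma$ is not as claimed, then $\lambda \leq 3m\mu$.
  Hence, $r = \lambda - \mu + m \leq 4m\mu$ and $k = rm+\mu \leq 5m^2\mu$.
\end{proof}

\subsection{Counting subgraphs}

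The {\it type} of a tuple of vertices records which of its entries are equal
and which are adjacent. For $j \geq 1$, we say that $F: X^j \to \Zz$ has
{\it order at most $c$} if
\[
  F(x) = \sum_{w \in X^c} \phi(x,w)
\]
for an integer valued function $\phi$ which depends only on the type of $(x,w)$.
If $\phi$ is the characteristic function of a single type, then we call $F$
{\it basic}. Basic functions take values between $0$ and $v^c$, and every
function of order at most $c$ is an integer combination of them.

A function of order at most $c$ has order at most $c+1$, as we can force a
new summation variable to equal $x_1$. Constants, equality and adjacency
have order $0$. The order does not increase under integer linear combinations,
or under permuting, identifying or adding variables.
Orders add up under multiplication, and summing over one of the variables
increases the order by at most $1$. We use these rules without comment.

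Call a function on $X^2$ {\it uniform} if its value at $(x,y)$ depends only on
whether $x,y$ are equal, adjacent, or distinct and nonadjacent.

\begin{Fact}\label{fact:uniform}
  Every $F: X^2 \to \Zz$ of order at most $t-2$ is uniform.
\end{Fact}
\begin{proof}
  For $x \neq y$, a basic function counts the embeddings of some graph on at
  most $t$ vertices with two prescribed images $x,y$, or it vanishes.
  This settles distinct pairs. For equal pairs apply this to
  $(x,y) \mapsto F(x,x)$, and note that each vertex has a neighbor.
\end{proof}

A {\it $(j,c)$-function} is a function $F(\cdot,a): X \to \Zz$, where $F$
has order at most $c$ and $a \in X^j$ is a fixed tuple of {\it parameters}.
Say that $a$ {\it $c$-separates} $(x,y)$ if $F(x,a) \neq F(y,a)$ for some $F$
of order at most $c$. The central quantity of this paper is
\[
  \beta(j,c) = \max_{a \in X^j} \;
  \frac{|\{ (x,y) \in X^2 : a \text{ $c$-separates } (x,y) \}|}{v^2}.
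\]
It is nondecreasing in $j$ and in $c$. If the support of a $(j,c)$-function
has density $\delta \leq \frac12$, then
\begin{equation}\label{eq:support}
  \beta(j,c) \geq 2\delta(1-\delta) \geq \delta.
\end{equation}

\subsection{Counting modulo a prime}\label{sec:modp}

Let $p$ be a prime. Call $S \subseteq X^j$ {\it $(p,c)$-definable} if
$1_S \equiv F \pmod p$ for some $F$ of order at most $c$.
Then the complement of $S$ is $(p,c)$-definable too, and the intersection
of $S$ with a $(p,c')$-definable set is $(p,c+c')$-definable.

The vertex condition controls the exact size of such sets.
To see this, we use the modulus amplifying polynomials of
Toda \cite{Toda1991} and of Beigel and Tarui \cite{BT1994}.

\begin{Lemma}\label{lem:count}
  Let $j,c \geq 1$ and $t \geq 6jcL$. If $S \subseteq X^2 \times X^j$ is
  $(p,c)$-definable, then $N(x,y) = |\{ a \in X^j : (x,y,a) \in S \}|$
  is uniform.
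\end{Lemma}
\begin{proof}
  Let $1_S \equiv F \pmod p$ with $F$ of order at most $c$. Put $e = jL+1$ and
  \[
    Q(z) = \sum_{i=e}^{2e-1} \binom{2e-1}{i} z^i (1-z)^{2e-1-i}.
  \]
  In $\Zz[z]$, $Q$ is divisible by $z^e$, and by the binomial theorem
  $1-Q$ is divisible by $(1-z)^e$. Hence, $Q(F) \equiv 1_S \pmod{p^e}$, so
  \[
    N(x,y) \equiv \sum_{a \in X^j} Q(F(x,y,a)) \pmod{p^e}.
  \]
  The right hand side has order at most $(2e-1)c+j \leq t-2$, so it is uniform.
  As $0 \leq N \leq v^j < p^e$, the congruence determines $N$.
\end{proof}

The second device is due to Razborov \cite{Razborov1987} and
Smolensky \cite{Smolensky1987}.

\begin{Lemma}\label{lem:zeros}
  For any family of functions on $X^j$ of order at most $c$, the set $S$ of
  their common zeros modulo $p$ is $(p,2jLpc)$-definable.
\end{Lemma}
\begin{proof}
  Put $e = jL+1$. Choose $F_1, \ldots, F_e$ independently and uniformly from
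  the $\Ff_p$-span of the family. A tuple outside $S$ is a zero of all $F_i$
  with probability $p^{-e} < v^{-j}$. Hence, for some choice there is no such
  tuple, and then $1_S \equiv \prod_i (1-F_i^{p-1}) \pmod p$.
\end{proof}

\section{From subgraph counts to automorphisms}\label{sec:aut}

\subsection{Averaging a set}

The definition of $\beta(j,c)$ asks only for one good tuple of parameters,
which might be very atypical. The vertex condition turns it into a
random set that treats all edges alike and all nonedges alike.

\begin{Lemma}\label{lem:design}
  There is an absolute constant $C_1$ with the following property.
  Let $j,c \geq 1$, $\beta = \beta(j,c) > 0$, and $t \geq C_1 j^2c^2L^4$.
  Then there are a prime $p = O(cL)$, a $(p,O(c^2L))$-definable set
  $S \subseteq X \times X^{j+2}$, and a random tuple $\omega \in X^{j+2}$
  such that $Z = \{ x : (x,\omega) \in S \}$ satisfies the following.
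  \begin{enumerate}
    \item Each set $Y$ with $|Y| \geq 2$ is split by $Z$ with probability
    at least $\beta/128$.
    \item Each set $Y$ with $|Y| \geq \max\{2, 1/(4\eta)\}$ is split by $Z$
    with probability at least $1/(20+800\eta/\beta)$.
  \end{enumerate}
\end{Lemma}
\begin{proof}
  Let $a_0 \in X^j$ attain $\beta$. For each pair $(x,y)$ which is
  $c$-separated by $a_0$, there is a basic $F$ with
  $0 < |F(x,a_0) - F(y,a_0)| \leq v^c$. By Chebyshev's estimate, the product
  of the primes up to some $P = O(cL)$ exceeds $v^{2c}$. Choose a prime
  $p \leq P$ with probability proportional to $\log p$. It divides the above
  difference with probability at most $\frac12$. Next choose a uniformly random
  element $F$ of the $\Ff_p$-space of functions of order at most $c$ modulo $p$,
  and a uniformly random subset $R$ of $\Ff_p$. With probability at least
  $\frac18$, exactly one of $F(x,a_0)$ and $F(y,a_0)$ lies in $R$.
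  Fix $p$, $F$ and $R$ such that this happens for at least $\beta v^2/8$ pairs.

  For $a \in X^j$ put $D_a = \{ x : F(x,a) \in R \}$. As $1_R$ is a polynomial
  of degree less than $p$ over $\Ff_p$, the set $\{ (x,a) : x \in D_a \}$ is
  $(p,pc)$-definable. Let $b(a) = \delta(1-\delta)$, where $\delta$ is the
  density of $D_a$, and let $b^* = \max_a b(a)$. Then
  $\frac14 \geq b^* \geq b(a_0) \geq \beta/16$.

  Put $h = jL$. Let $\omega = (a,w_1,w_2)$, where $a$ is chosen with
  probability proportional to $b(a)^h$, and $w_1,w_2$ are independent uniform
  vertices. Put
  \[
    Z = \begin{cases}
      D_a & \text{if } w_1,w_2 \notin D_a,\\
      X \setminus D_a & \text{if } w_1,w_2 \in D_a,\\
      \emptyset & \text{otherwise.}
    \end{cases}
  \]
  The corresponding set $S$ is $(p,3pc)$-definable.

  Up to a constant factor, $\Pr(x,y \in Z)$ is the number of tuples
  $(\omega,u_1,\ldots,u_{2h})$ with $x,y \in Z$, with $u_1, \ldots, u_h \in D_a$,
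  and with $u_{h+1}, \ldots, u_{2h} \notin D_a$. These tuples have length
  $O(jL)$, and the condition is $(p,O(jc^2L^2))$-definable.
  By Lemma \ref{lem:count}, $\Pr(x,y \in Z)$ is uniform. In particular,
  $\pi = \Pr(x \in Z)$ does not depend on $x$.

  Let $\zeta$ be the density of $Z$. Given $a$, it equals $\delta$ with
  probability $(1-\delta)^2$, it equals $1-\delta$ with probability $\delta^2$,
  and otherwise it is zero. Hence, $\pi = \Ex \zeta = \Ex b(a)$ and
  $\Ex \zeta^2 = 2\Ex b(a)^2 \leq 2b^*\pi$.
  Writing $\langle \cdot \rangle$ for the unweighted average over $X^j$,
  Jensen's inequality gives
  \[
    \pi = \frac{\langle b^{h+1} \rangle}{\langle b^h \rangle}
    \geq \langle b^h \rangle^{1/h} \geq b^* v^{-j/h}
    \geq \frac{b^*}{2} \geq \frac{\beta}{32}.
  \]
  Thus, $\Ex\zeta^2 \leq \min\{ \frac12\pi, 4\pi^2 \}$. By uniformity and
  Fact \ref{fact:eta}.2, all $x \neq y$ satisfy
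  \[
    \Pr(x,y \in Z) \leq \Ex\zeta^2 + \rho(\pi - \Ex\zeta^2)
    \leq \min\{ \tfrac34\pi,\ 4\pi^2 + \eta\pi \}.
  \]
  Let $q$ be the probability that $Z$ splits $Y$. The first of these bounds gives
  $q \geq \pi/4$, which shows the first part. For the second part, the
  Cauchy-Schwarz inequality gives
  \[
    \Pr(Y \cap Z \neq \emptyset)
    \geq \frac{(\Ex|Y \cap Z|)^2}{\Ex |Y \cap Z|^2}
    \geq \frac{\pi^2}{\pi/|Y| + 4\pi^2 + \eta\pi}
    \geq \frac{1}{4+5\eta/\pi}.
  \]
  The left hand side is $q + \Pr(Y \subseteq Z) \leq q + \pi \leq 5q$.
\end{proof}

\subsection{Naming vertices}

We now give each vertex a short name by sampling, as Babai \cite{Babai1980}
did with neighborhoods in place of our sets $Z$. Then we move the whole system
of names from one pair of vertices to another.

\begin{Proposition}\label{prop:rank3}
  There is an absolute constant $C_2$ with the following property.
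  If $j,c \geq 1$, $\beta = \beta(j,c) > 0$, and
  $t \geq C_2 j^2c^3L^7\beta^{-3}$, then $\Gamma$ is a rank $3$ graph.
\end{Proposition}
\begin{proof}
  Take $p$ and $S$ from Lemma \ref{lem:design}, and put
  $J = \lceil 256L/\beta \rceil$. For
  $a = (\omega_1, \ldots, \omega_J) \in X^{J(j+2)}$ define the {\it name}
  of a vertex $w$ by
  \[
    \kappa_a(w) = (1_S(w,\omega_1), \ldots, 1_S(w,\omega_J)) \in \{0,1\}^J.
  \]
  If the $\omega_i$ are independent copies of $\omega$, then two vertices
  share a name with probability at most $v^2(1-\beta/128)^J < 1$.
  Hence, we can fix $a_0$ such that $\kappa_{a_0}$ is injective.

  For $u \in \{0,1\}^J$ there is a function $K_u(w,a)$ of order $O(Jc^2L)$
  which modulo $p$ is $1$ if $\kappa_a(w) = u$, and $0$ otherwise.
  Consider the following functions of $(x,y,a)$, for all $u,u' \in \{0,1\}^J$:
  \begin{equation}\label{eq:family}
    \sum_w K_u(w,a), \quad \sum_{w \sim w'} K_u(w,a)K_{u'}(w',a), \quad
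    K_u(x,a), \quad K_u(y,a).
  \end{equation}
  Here the second sum runs over ordered adjacent pairs.
  All of these have order $O(Jc^2L)$. Fix $x_0,y_0 \in X$, and let $S'$ be the
  set of all $(x,y,a)$ at which each function in \eqref{eq:family} is congruent
  modulo $p$ to its value at $(x_0,y_0,a_0)$. By Lemma \ref{lem:zeros}, $S'$ is
  $(p,O(J^2jc^3L^3))$-definable. Hence, Lemma \ref{lem:count} applies to $S'$
  once $t$ exceeds a bound which is
  $O(J^3j^2c^3L^4) = O(j^2c^3L^7\beta^{-3})$.

  Let $(x,y)$ have the same type as $(x_0,y_0)$. As $(x_0,y_0,a_0) \in S'$,
  Lemma \ref{lem:count} provides a tuple $a$ with $(x,y,a) \in S'$.
  By the first functions in \eqref{eq:family}, each of the $v$ names in the
  image of $\kappa_{a_0}$ is taken by $\kappa_a$ a number of times which is
  $1$ modulo $p$, so at least once. There are only $v$ vertices, so $\kappa_a$
  is injective and has the same image as $\kappa_{a_0}$.
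  Thus, $g = \kappa_a^{-1} \circ \kappa_{a_0}$ is a permutation of $X$.
  Modulo $p$, the second functions now record whether the vertices named
  $u$ and $u'$ are adjacent. Hence, $g$ is an automorphism.
  By the remaining functions, $g(x_0) = x$ and $g(y_0) = y$.
\end{proof}

\section{Separating vertices}\label{sec:sep}

It remains to bound $\beta(j,c)$ from below. Call $Y \subseteq X$ {\it small}
if $|Y| \leq 1/(4\eta)$, and {\it wide} if $|\Gamma(Y)| \geq v/4$.

\begin{Lemma}\label{lem:wide}
  Let $\eta \leq \frac1{12}$ and $Y \subseteq X$.
  \begin{enumerate}
    \item If $Y$ is small and nonempty, then the set $U$ of vertices with
    exactly one neighbor in $Y$ is wide.
    \item If $Y$ is not small, then $|\Gamma(Y)| \geq k/(8\eta)$.
  \end{enumerate}
\end{Lemma}
\begin{proof}
  Let $Y$ be small and $x \in Y$. By Fact \ref{fact:eta}.1, at least $\frac34 k$
  neighbors of $x$ lie in $U$. Each of them has $k-\lambda-1$ neighbors at
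  distance $2$ from $x$, and a vertex is counted at most $\mu$ times in this way.
  Hence,
  \[
    |\Gamma(U)| \geq \frac{3k(k-\lambda-1)}{4\mu} = \tfrac34(v-k-1) \geq v/4.
  \]
  We also see that $|U| \geq \frac34 k|Y|$. For the second part, apply this
  to a subset of size $\lfloor 1/(4\eta) \rfloor \geq 1/(6\eta)$.
\end{proof}

\subsection{Swapping parameters}

In the next lemma $p$ is a prime or zero, where congruence modulo zero means
equality. The {\it $p$-support} of $f: X \to \Zz$ is the set of all $x$ with
$f(x) \not\equiv 0 \pmod p$.

\begin{Lemma}\label{lem:swap}
  Let $\eta \leq \frac1{12}$, $j,c \geq 1$ and $0 < \gamma \leq \frac18$. Put
  \[
    N = \lceil 4(L+2)^2/\gamma \rceil, \qquad j' = N(j+4), \qquad c' = 2Nc+1.
  \]
  Let $H: X \times X^j \to \Zz$ have order at most $c$ and take only the values
  $0$ and $1$ modulo $p$. Let $\omega \in X^j$ be a random tuple, and let $Z$
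  be the $p$-support of $H(\cdot,\omega)$. Suppose that whenever the
  $p$-support of a $(j',c')$-function is neither small nor wide, it is split by
  $Z$ with probability at least $\gamma$. Then $\beta(j',c') \geq 1/(16N)$.
\end{Lemma}
\begin{proof}
  Suppose that $\beta(j',c') < 1/(16N)$. Let $a = (\omega_1, \ldots, \omega_N)$
  consist of independent copies of $\omega$. Independently, let
  $s = (s_{i,1},s_{i,2},s_{i,3},s_{i,4})_{1 \leq i \leq N}$ be uniform
  in $X^{4N}$.

  \medskip\noindent{\it A random process.}
  We start with the constant function $f = 1$ on $X$ and modify it in $N$ steps,
  always keeping its $p$-support $Y$ nonempty. Step $i$ is as follows.
  \begin{enumerate}
    \item[(a)] If $Y$ is wide, multiply $f$ by
    $1_{\Gamma(s_{i,1})} - 1_{\Gamma(s_{i,2})}$, provided that the product has
    nonempty $p$-support.
    \item[(b)] If $Y$ is small and not wide, replace $f$ by $Af$.
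    By Lemma \ref{lem:wide}.1, the new $p$-support is wide.
    \item[(c)] If $Y$ is neither small nor wide, and the $p$-support of
    $H(\cdot,\omega_i)$ splits $Y$, multiply $f$ by $H(\cdot,\omega_i)$ or
    by $1-H(\cdot,\omega_i)$, so that at most half of $Y$ remains.
  \end{enumerate}
  Call the step {\it successful} if one of these operations is carried out.
  Otherwise $f$ stays as it is. Each step increases the order by at most $c$,
  so $f$ is always a $(j',Nc)$-function with parameters $(a,s)$.

  Given the earlier steps, each step is successful with probability at least
  $\gamma$. In case (c) this is our hypothesis. In case (a), $s_{i,1}$ has a
  neighbor $y \in Y$ with probability at least $\frac14$, and then $s_{i,2}$ is
  not adjacent to $y$ with probability at least $\frac12$.
  Hence, the number of successes dominates a binomial variable of mean
  $N\gamma \geq 4(L+2)^2$. By Chebyshev's inequality, it is at least $(L+2)^2$
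  with probability at least $\frac34$.

  There are at most $L$ successes of kind (c) in a row, and the next success
  after one of kind (b) is of kind (a). So among any $L+2$ consecutive
  successes one is of kind (a). Let $I$ be the set of successful steps of
  kind (a). We have shown that $|I| > L$ with probability at least $\frac34$.

  \medskip\noindent{\it Typical tuples.}
  Given $a$, call $s,s' \in X^{4N}$ equivalent if $G(a,s) = G(a,s')$ for all
  $G$ of order at most $c'$. Let $s,s'$ be independent and uniform, and pass
  from $s$ to $s'$ by changing one entry at a time. At each change, regard $a$
  and the other $4N-1$ entries as parameters. The old and the new entry are
  independent uniform vertices, so the equivalence class changes with
  probability at most $\beta(j',c')$. Thus, $s$ and $s'$ are equivalent with
  probability at least $1 - 4N\beta(j',c') \geq \frac34$.
  Hence, one class $\cG(a)$ contains at least three quarters of $X^{4N}$.
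  A permutation of the $4N$ coordinates maps classes to classes of the same
  size, so it fixes $\cG(a)$.

  We can now fix an outcome $(a,s)$ with $|I| > L$ and $s \in \cG(a)$. Then
  \begin{equation}\label{eq:symmetric}
    G(a,s) = G(a,s')
  \end{equation}
  for all $G$ of order at most $c'$ and all rearrangements $s'$ of $s$.

  \medskip\noindent{\it Too many orthogonal vectors.}
  Take the sequence of operations which was carried out for this outcome, and
  perform the same sequence for arbitrary values of the parameters.
  This defines a function $F$ of order at most $Nc$ such that $F(\cdot,a,s)$
  is the final $f$, which is nonzero. All operations are linear in $f$.
  Hence, for $i \in I$ the function $F$ changes its sign when the coordinates
  $(i,1)$ and $(i,2)$ of its last argument are interchanged. It does not depend
  on the coordinates $(i,3)$ and $(i,4)$.

  For $\sigma \subseteq I$, obtain $F_\sigma$ from $F$ by interchanging the
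  coordinates $(i,1),(i,2)$ with $(i,3),(i,4)$ for each $i \in \sigma$.
  Put $f_\sigma = F_\sigma(\cdot,a,s) \in \mathbb{R}^X$. Then
  $\langle f_\sigma, f_\tau \rangle$ is the value at $(a,s)$ of
  \[
    G_{\sigma\tau} = \sum_{x \in X} F_\sigma(x,\cdot,\cdot) F_\tau(x,\cdot,\cdot),
  \]
  which has order at most $c'$. By \eqref{eq:symmetric},
  $\langle f_\sigma,f_\sigma \rangle = \langle f,f \rangle > 0$.
  Let $\sigma \neq \tau$, say $i \in \tau \setminus \sigma$.
  Interchanging $(i,1)$ and $(i,2)$ changes the sign of $F_\sigma$ and fixes
  $F_\tau$, so it changes the sign of $G_{\sigma\tau}$.
  By \eqref{eq:symmetric}, $\langle f_\sigma,f_\tau \rangle = 0$.
  Thus, $\mathbb{R}^X$ contains $2^{|I|} > v$ pairwise orthogonal nonzero
  vectors, a contradiction.
\end{proof}

\subsection{Growing a set}

We apply Lemma \ref{lem:swap} twice. The first time we have no set $Z$ to split
with. If the hypothesis of the lemma fails, then the offending function
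supplies what is needed for the second time.
For Latin square graphs and Steiner graphs we grow a set of lines instead,
in the spirit of the work of Babai and Wilmes \cite{BW2013} and of
Chen, Sun and Teng \cite{CST2013} on Steiner designs.

\begin{Proposition}\label{prop:first}
  Suppose that $\Gamma$ is neither a triangular graph nor a lattice graph.
  Then there are $j,c = O(L^2)$ such that $\beta(j,c) \geq \eta/288$ or
  $\beta(j,c) = \Omega(L^{-2})$.
\end{Proposition}
\begin{proof}
  Suppose first that $k \leq 5m^2\mu$. Then
  \[
    \eta^2 \leq \frac{2}{m^2} + \frac{2\mu}{k} \leq \frac{12\mu}{k}
    \leq \frac{24k}{v}.
  \]
  If $\eta > \frac1{12}$, then the neighborhood of a vertex has density between
  $\eta/288$ and $\frac12$, and we are done by \eqref{eq:support}.
  So let $\eta \leq \frac1{12}$. Consider Lemma \ref{lem:swap} with $p=0$,
  $H=0$, $j=c=1$ and $\gamma = \frac18$, so that $N,j',c' = O(L^2)$.
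  If the support of each $(j',c')$-function is small or wide, then the lemma
  gives $\beta(j',c') = \Omega(L^{-2})$. Otherwise, let $f$ be a
  $(j',c')$-function whose support $Y$ is neither. Then $A(f^2)$ is a
  $(j',2c'+1)$-function with support $\Gamma(Y)$. Its density is less than
  $\frac14$, and by Lemma \ref{lem:wide}.2 it is at least
  $k/(8\eta v) \geq \eta/192$. Again we are done by \eqref{eq:support}.

  Now suppose that $k > 5m^2\mu$. Then $\eta \leq 2/m$, and $\Gamma$ is the
  collinearity graph of a partial geometry as in Fact \ref{fact:claw}.
  For $m=2$ this is a lattice graph or a triangular graph, so $m \geq 3$.
  Let $n$ be the number of points on a line. Then
  \[
    k = m(n-1), \qquad \mu = m\alpha, \qquad
    v = n\Bigl(1 + \frac{(n-1)(m-1)}{\alpha}\Bigr).
  \]
  Hence, $n > 5m^2\alpha$ and $\frac23 n^2 \leq v \leq n^2$,
  and there are $vm/n \leq mn$ lines.

  For each line $\ell$, $1_\ell$ is an $(L,0)$-function. Indeed, a point off
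  $\ell$ is adjacent to each of $L$ independent random points of $\ell$ with
  probability $(\alpha/n)^L < 1/v$. So for some choice of these points, $\ell$
  is the set of vertices which are equal or adjacent to each of them.

  Let $\cL$ be a nonempty set of at most $n/4$ lines. Two lines meet in at most
  one point, so at least $\frac34 n|\cL|$ points lie on exactly one line
  of $\cL$. Each of these lies on $m-1$ other lines. Hence, some line
  $\ell \notin \cL$ contains at least
  $\frac34 |\cL|(m-1)/m \geq \frac12|\cL|$ of them.
  Obtain $\cL'$ from $\cL$ by adding all lines through the points of
  $\ell \cap \bigcup \cL$. There are at most $|\cL|$ such points. Each of them
  contributes at most $m-1$ new lines, and one which lies on only one line of
  $\cL$ contributes $m-2 \geq 1$ new lines besides $\ell$. Different points of
  $\ell$ share no line besides $\ell$, so
  \[
    \tfrac32 |\cL| \leq |\cL'| \leq m|\cL|.
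  \]
  Moreover, if $f \geq 0$ has support $\bigcup \cL$, then
  $f + (A+I)(f1_\ell) \geq 0$ has support $\bigcup \cL'$.
  This operation adds $L$ parameters and increases the order by at most $1$.

  Start with a single line and repeat this as long as $|\cL| \leq n/(4m)$.
  After $O(L)$ rounds we have $n/(4m) < |\cL| \leq n/4$, and $\bigcup \cL$ is
  the support of an $(O(L^2),O(L))$-function. Its size is at most
  $n^2/4 \leq \frac38 v$, and at least
  $\frac34 n|\cL| \geq 3v/(16m) \geq \frac{3}{32}\eta v$.
  Now \eqref{eq:support} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Triangular graphs and lattice graphs have rank $3$, so we can take
  $j,c = O(L^2)$ as in Proposition \ref{prop:first}, with $j,c \geq 1$.
  We claim that
  \begin{equation}\label{eq:final}
    \beta(j',c') = \Omega(L^{-2}) \quad \text{for some } j' = O(L^4)
    \text{ and } c' = O(L^7).
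  \end{equation}
  This follows at once from Proposition \ref{prop:first}, unless
  $\eta \leq \frac1{12}$ and $\beta(j,c) \geq \eta/288$.
  In that case we use Lemma \ref{lem:design}, whose lower bound on $t$ is
  $O(L^{12})$. It gives a prime $p$, a function $H \equiv 1_S \pmod p$ of order
  $O(L^5)$, and a random tuple $\omega$ of length $O(L^2)$, such that the
  $p$-support of $H(\cdot,\omega)$ splits each set which is not small with
  probability at least $\gamma = 1/(20 + 800 \cdot 288)$.
  Hence, Lemma \ref{lem:swap} applies with $N = O(L^2)$, and it yields
  \eqref{eq:final}.

  By \eqref{eq:final}, the lower bound on $t$ in Proposition \ref{prop:rank3}
  is $O(L^8 \cdot L^{21} \cdot L^7 \cdot L^6) = O(L^{42})$.
  Thus, if $C$ is large enough, $\Gamma$ is a rank $3$ graph.
\end{proof}

\end{document}
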